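\documentclass[reqno]{amsart}

\usepackage{a4wide}
\usepackage{color}
\usepackage{mathrsfs}
\usepackage{mathtools}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\A}{{\sf A}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{{\rm conv}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\step}[2]{\smallskip\noindent{\color{blue}\textsc{Step #1:} #2.}}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

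\title[Finsler fillings of the circle]
{Finsler fillings of the circle with less area than the hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a compact orientable Finsler surface which fills the Riemannian circle isometrically and has smaller Holmes--Thompson area than the hemisphere. Hence Gromov's filling area conjecture is false for non-reversible Finsler metrics, although by a theorem of Ivanov it holds for all Finsler discs. More generally, the area of every Finsler surface bounded by a circle can be lowered by adding handles, without shortening any boundary distance. As an application, we find an asymmetric norm for which flat discs minimise area among discs, but not among integral currents.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
An integral $1$-current is a sum of injective Lipschitz curves and loops, with no cancellation of mass. This fact goes back to Federer \cite[4.2.25]{federer}. Bonicatto, Del Nin and Pasqualetto \cite{BDP} proved it for the metric currents of Ambrosio and Kirchheim \cite{AK}, together with a decomposition into indecomposable components in every dimension. In particular, no integral current joining two points is shorter than the best curve between them. In dimension two an indecomposable current can have any genus, and it is a basic problem to decide when such currents do better than discs.

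The best known instance is Gromov's \textit{filling area conjecture} \cite{gromov}. Let $\Sone=\R/2\pi\Z$ be endowed with its arc distance $\rho$. A compact surface $M$ with $\partial M=\Sone$ is an \textit{isometric filling} of the circle if its distance restricts to $\rho$ on the boundary. The conjecture states that every orientable Riemannian isometric filling has area at least $2\pi$, the area of the hemisphere. It holds for discs by Pu's inequality \cite{pu}, and in genus one by a theorem of Bangert, Croke, Ivanov and Katz \cite{BCIK}. For approaches based on metric currents we refer to Z\"ust \cite{zust1,zust2}.

Filling problems are Plateau problems in normed spaces, so they lead naturally to Finsler metrics. For the Holmes--Thompson (or symplectic) area, two results of opposite sign are known:
\begin{itemize}
\item[\( (\rm i)\)] A Finsler disc whose geodesics are minimising has least area among all Finsler \textit{discs} with the same or larger boundary distances. This is due to Ivanov \cite{ivanov1,ivanov2}, and in \cite{ivanov2} the metrics need not be reversible. For flat discs in normed spaces see Burago and Ivanov \cite{BI02}.
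\item[\( (\rm ii)\)] The area density is not convex, as shown by Busemann, Ewald and Shephard \cite{BES}. Consequently, a large \textit{multiple} of a flat disc need not minimise area \cite{BI02,BI04}.
\end{itemize}
The case in between is the one that concerns the filling area conjecture: the boundary has multiplicity one and the topology is free. It does not follow formally from \( (\rm ii)\), since there are non-convex densities for which flat discs do minimise among surfaces \cite[Theorem 5]{BI04}. For symmetric norms it is recorded as an open problem in \cite[Section 1]{BI12}. Cossarini \cite{cossarini} gave a discrete reformulation of the conjecture for reversible Finsler metrics and proved it for M\"obius bands.

In this paper we answer the question, in the negative, for the class of metrics considered in \( (\rm i)\). All the metrics in the following statements are smooth and strongly convex.
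\begin{itemize}
\item[\( (\rm a)\)] The circle has an \textit{orientable} isometric Finsler filling of area strictly less than $2\pi$ (Theorem \ref{thm:main}). It also has isometric fillings by M\"obius bands of area at most $\frac74\pi+\eps$, for every $\eps>0$ (Theorem \ref{thm:mobius}).
\item[\( (\rm b)\)] \textit{Every} compact Finsler surface bounded by a circle can be replaced by one with more handles, smaller area, and boundary distances that are at least as large (Theorem \ref{thm:all}). Thus there is no disc for which Ivanov's theorem extends to orientable competitors of arbitrary genus.
\item[\( (\rm c)\)] There is an asymmetric norm on a finite-dimensional space for which a flat disc of multiplicity one does not minimise area among integral currents, although all flat discs minimise among Lipschitz discs (Theorem \ref{thm:currents}).
\end{itemize}
Our metrics are not reversible, and the construction uses this in an essential way. We do not settle the reversible Finsler problem, nor Gromov's original Riemannian conjecture.

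The idea behind \( (\rm a)\) is to create multiplicity inside a filling whose boundary has multiplicity one. Given an integer $m$ and a small $a>0$, we build a rotationally symmetric filling of area $2\pi+2\pi a^2$ whose inner part can be wrapped $m$ times around itself without producing any shortcut. The wrapped part has area of order $a/m$, and a fixed proportion of it is flat, with a hexagonal dual ball. There the filling is an $m$-fold multiple of a flat region, so that \( (\rm ii)\) applies if $m$ is chosen properly. The gain is linear in $a$, whereas the loss is quadratic.

The main external input is the theorem of Burago and Ivanov on chains with prescribed tangent planes \cite{BI04}, which we use in the polyhedral form given by De Rosa, Lei and Young \cite{DLY}. Our length estimates are a version of Clairaut's integral. Piecewise flat metrics with triangular dual balls, on which the construction is modelled, are the basis of the discretisation of non-reversible surfaces in \cite{cossarini}.

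To obtain \( (\rm b)\), we insert a small copy of the surface from \( (\rm a)\) into a Euclidean disc. We then insert Euclidean discs into an arbitrary Finsler surface by lamination. Statement \( (\rm c)\) follows by extending linear functions from the boundary.

\subsubsection*{Structure of the paper}
Section \ref{sec:reminder} fixes the terminology, recalls the results that we quote, and reduces everything to piecewise continuous metrics on complexes. In Section \ref{sec:layers} we introduce stacks of flat cylinders and construct the M\"obius band. The orientable filling is built in Section \ref{sec:orientable}, and arbitrary Finsler surfaces are treated in Section \ref{sec:all}. Section \ref{sec:applications} is about integral currents.

\section{Reminder on Finsler fillings}\label{sec:reminder}

\subsection{Gauges and Holmes--Thompson area}
A \textbf{gauge} on a finite-dimensional real vector space $V$ is a convex, positively $1$-homogeneous function $F\colon V\to[0,\infty)$. It is the support function of its \textbf{dual ball}
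\[
K_F\coloneqq\big\{\xi\in V^*\,:\,\xi(v)\leq F(v)\text{ for every }v\in V\big\},
\]
which can be any compact convex set containing the origin. A \textbf{Minkowski norm} is a gauge which is smooth and positive on $V\setminus\{0\}$ and whose square has positive definite Hessian there. In this case the origin is interior to $K_F$, and $\partial K_F$ is smooth with positive curvature. We do not require that $F(-v)=F(v)$. A \textbf{Finsler metric} on a surface is a smooth field of Minkowski norms on its tangent planes.

Given a continuous field of gauges $(F_z)_z$ on a surface $M$, its \textbf{Holmes--Thompson area} is
\[
\A(M)\coloneqq\frac1\pi\int_M|K_{F_z}|\,\d z.
\]
Here $\d z$ and $|\cdot|$ are the Lebesgue measures in a chart and in the dual coordinates. This is the usual area for a Riemannian metric, and it is multiplied by $b^2$ when the gauges are multiplied by $b$.

For a gauge $F$ on $V$ we set
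\[
\Psi_F(v\wedge w)\coloneqq\frac1\pi\Big|\big\{(\xi(v),\xi(w))\,:\,\xi\in K_F\big\}\Big|,\quad\text{ for every }v,w\in V.
\]
This is an even, $1$-homogeneous, continuous function of simple $2$-vectors. If $T$ is a rectifiable $2$-current in $V$ with multiplicity $\theta$ and unit orientation $\tau$, relative to any auxiliary Euclidean structure, then its area is $\A_F(T)\coloneqq\int|\theta|\,\Psi_F(\tau)\,\d\mathcal H^2$.

We will use the following two results. The first one is needed only in Theorem \ref{thm:currents}(i).

\begin{theorem}[Minimality among discs \cite{ivanov2}]\label{thm:ivanov}
Let $F_0$, $F$ be Finsler metrics on the closed disc $B$, with induced distances $\sfd_{F_0}$, $\sfd_F$. Suppose that all geodesics of $F_0$ are minimising and that $\sfd_F(p,q)\geq\sfd_{F_0}(p,q)$ for every $p,q\in\partial B$. Then the area of $F$ is at least the area of $F_0$.
\end{theorem}

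\begin{theorem}[Chains with prescribed tangent planes {\cite{BI04}, \cite[Proposition 3.2]{DLY}}]\label{thm:BI}
Let $F$ be a gauge on $\R^n$. Let $v,w,v_1,w_1,\ldots,v_k,w_k\in\Q^n$ satisfy $0\neq v\wedge w=\sum_jv_j\wedge w_j$, and let $D$ be the oriented parallelogram spanned by $v,w$. Then for every $\eps>0$ there is a polyhedral $2$-chain $P$ with rational coefficients such that
\[
\partial P=\partial\cur{D},\qquad\A_F(P)\leq\sum_{j=1}^k\Psi_F(v_j\wedge w_j)+\eps.
\]
\end{theorem}
In \cite{DLY} the parallelogram is a coordinate square. The conclusion there is that the distribution of the tangent planes of $P$ is arbitrarily close, in total variation, to the atomic measure determined by the $v_j\wedge w_j$. The above statement follows by a rational change of basis and by integrating $\Psi_F$.

\subsection{Finsler complexes and fillings}
\begin{definition}[Finsler complex]
A \textbf{Finsler complex} is a finite simplicial complex $\X$ that is a union of triangles, with a continuous field of gauges on each closed triangle. No compatibility along edges is required.
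\end{definition}
A \textbf{path} in $\X$ is a finite concatenation of $C^1$ arcs. Each arc is assigned to a triangle containing it, and its length is measured with the gauges of that triangle. We denote by $\sfd_\X(p,q)$ the infimum of the lengths of the paths from $p$ to $q$. The area of a simplicial chain $T=\sum_\Delta\theta_\Delta\cur{\Delta}$ is $\A(T)\coloneqq\sum_\Delta|\theta_\Delta|\A(\Delta)$. Spaces obtained by gluing finitely many compact surfaces along piecewise smooth curves will be regarded as Finsler complexes by means of a sufficiently fine triangulation.

\begin{definition}[Filling]
A \textbf{boundary datum} is a function $\delta\colon\Sone\times\Sone\to[0,\infty)$ that satisfies the triangle inequality and the bound $\delta\leq\Lambda\rho$ for some $\Lambda>0$. A \textbf{filling} of $\delta$ is a Finsler complex $M$ which is a connected surface with $\partial M=\Sone$ and satisfies $\sfd_M\geq\delta$ on $\Sone\times\Sone$.
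\end{definition}

\begin{remark}[Surgery]\label{rmk:surgery}{\rm
Let $E$ be a closed disc in a Finsler complex $\X$, meeting the rest of $\X$ only along $\partial E$. Attach another complex $E'$ to $\X$ along $\partial E$, and suppose that $\sfd_{E'}\geq\sfd_E$ on $\partial E\times\partial E$. Then the distances between points of $\X$ do not decrease, because each excursion of a path into $E'$ can be traded for an excursion into $E$, with an arbitrarily small error. Removing the interior of $E$ afterwards can only increase the remaining distances.
\fr}\end{remark}

\subsection{From chains to smooth surfaces}
The next two lemmas are of a standard kind. We prove them because our gauges are asymmetric and may be degenerate.

\begin{lemma}[Chains give orientable fillings]\label{lem:chain}
Let $\X$ be a Finsler complex containing $\Sone$ as a subcomplex, and let $\delta$ be a boundary datum with $\sfd_\X\geq\delta$ on $\Sone\times\Sone$. Let $T$ be a simplicial $2$-chain in $\X$ with integer coefficients and $\partial T=\cur{\Sone}$. Then $\delta$ has an orientable filling of area at most $\A(T)$.
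\end{lemma}
\begin{proof}
Take $|\theta_\Delta|$ disjoint copies of each triangle $\Delta$, oriented according to the sign of $\theta_\Delta$. Since $\partial T=\cur{\Sone}$, the sides lying over each edge of $\X$ can be matched in pairs with opposite orientations, except for one positively oriented side over each edge of $\Sone$. Gluing the matched sides gives a compact oriented surface $M$ of area $\A(T)$, with a length-preserving projection to $\X$. The restriction of the projection to $\partial M$ preserves the orientation of each edge and covers each edge of $\Sone$ once, so it is a homeomorphism onto $\Sone$. The component of $M$ containing $\partial M$ is the required filling.
\end{proof}

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $\delta\leq\Lambda\rho$ be a boundary datum, $M$ a compact connected surface with $\partial M=\Sone$, and $A\geq0$. Suppose that for any $p_1,\ldots,p_n\in\Sone$ the functions $\delta(p_i,\cdot)$ have Lipschitz extensions $u_i\colon M\to\R$ with
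\begin{equation}\label{eq:hull}
\frac1\pi\int_M\big|\conv\{0,\d u_1,\ldots,\d u_n\}\big|\,\d z\leq A.
\end{equation}
Then for every $\eps>0$ there is a Finsler metric on $M$ of area at most $A+\eps$, whose distance $\sfd$ satisfies $\delta\leq\sfd\leq\Lambda\rho$ on $\Sone\times\Sone$. The assumption holds with $A=\A(M)$ whenever $M$ is a filling of $\delta$.
\end{lemma}
\begin{proof}
If $M$ is a filling, set $u_i(z)\coloneqq\inf_{p\in\Sone}\big(\delta(p_i,p)+\sfd_M(p,z)\big)$. This function extends $\delta(p_i,\cdot)$ and satisfies $u_i(z')-u_i(z)\leq\sfd_M(z,z')$. Hence it is Lipschitz and its differential lies in the dual ball almost everywhere, which proves the last assertion.

\step{1}{Construction of the metric}
Fix $h>0$ and glue $\Sone\times[0,2h]$ to $M$ along $\Sone\times\{2h\}$. The resulting surface $M'$ is diffeomorphic to $M$. On the collar let $F_0(\dot x,\dot y)\coloneqq(\Lambda^2\dot x^2+\dot y^2)^{1/2}$, and write $C\coloneqq\Sone\times[0,h]$. Choose $\eta>0$ such that
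\begin{equation}\label{eq:eta}
\sqrt{s^2+h^2}\geq s+2\eta,\quad\text{ for every }s\in[0,\pi\Lambda].
\end{equation}
Choose an $\eta$-net $p_1,\ldots,p_n$ in $(\Sone,\Lambda\rho)$, and extend the corresponding functions $u_i$ to the collar independently of $y$. There their differentials are mutually parallel and bounded by $F_0$. In particular, \eqref{eq:hull} holds on $M'$.

Mollification in charts approximates $u_i$ uniformly by smooth functions whose differentials are uniformly bounded and converge almost everywhere. After multiplying by a constant slightly less than $1$, we obtain smooth functions $v_i$ with the following properties: $|v_i-u_i|\leq\eta$; $\d v_i\leq F_0$ in a neighbourhood of $C$; and the continuous field of gauges $G\coloneqq\max\{0,\d v_1,\ldots,\d v_n\}$ has area at most $A+h$.

Every gauge can be approximated from above by Minkowski norms, and convex combinations of Minkowski norms are Minkowski norms. A partition of unity therefore gives a Finsler metric $F_1\geq G$ of area at most $A+2h$. Let $F\coloneqq\chi F_0+(1-\chi)F_1$, where the cut-off $\chi$ equals $1$ on $C$ and is supported in a sufficiently thin neighbourhood of $C$. Then $F\geq G$ everywhere, $F=F_0$ on $C$, and the area of $F$ is at most $A+3h+2\pi\Lambda h$. This is less than $A+\eps$ if $h$ is small.

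\step{2}{Boundary distances}
Moving along $\partial M'$ shows that $\sfd\leq\Lambda\rho$. Consider now a path from $p$ to $q$, where $p,q\in\partial M'$. If it stays in $C$, then its length is at least $\Lambda\rho(p,q)\geq\delta(p,q)$. Otherwise, let $(p',h)$ and $(q',h)$ be its first and last points on $\Sone\times\{h\}$. By \eqref{eq:eta}, its initial and final portions have length at least $\delta(p,p')+2\eta$ and $\delta(q',q)+2\eta$. Choose $i$ with $\Lambda\rho(p_i,p')\leq\eta$. The middle portion has length at least
\[
v_i(q',h)-v_i(p',h)\geq\delta(p_i,q')-\delta(p_i,p')-2\eta\geq\delta(p',q')-4\eta.
\]
By the triangle inequality, the total length is at least $\delta(p,q)$.
\end{proof}

\section{Stacks of flat cylinders}\label{sec:layers}
In this section we describe a family of rotationally symmetric complexes in which the absence of shortcuts reduces to finitely many inequalities.

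Let $I=[l,r]\subseteq[-1,1]$ be an interval containing $0$, let $w\colon I\to[0,\infty)$ be continuous and concave, and let $m\geq1$ be an integer. The \textbf{layer} with data $(I,w,m)$ is the cylinder $(\R/\frac{2\pi}m\Z)\times[0,1]$, with coordinates $(x,y)$ and with the constant gauge
\begin{equation}\label{eq:layer}
F(\dot x,\dot y)\coloneqq\max_{c\in I}\Big(c\,\dot x+\frac{w(c)}2|\dot y|\Big).
\end{equation}
Its dual ball is $\{(c,\zeta)\,:\,c\in I,\ |\zeta|\leq w(c)/2\}$, so its area is $\frac2m\int_Iw$. We call $\{y=0\}$ its top and $\{y=1\}$ its bottom.

\begin{definition}[Stack]
Let $L_1,\ldots,L_n$ be layers with data $(I_j,w_j,m_j)$, where $I_1\supseteq\dots\supseteq I_n$, $m_1=1$, and $m_j$ divides $m_{j+1}$. Their \textbf{stack} is obtained by attaching the bottom of each $L_j$ to the top of $L_{j+1}$ through the natural covering map. We identify the top of $L_1$ with $\Sone$. The \textbf{capped stack} is obtained by also gluing to the bottom of $L_n$ a disc with identically zero gauge.
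\end{definition}

\begin{lemma}[Absence of shortcuts]\label{lem:shortcut}
Let $\X$ be a stack. Write $I_j=[l_j,r_j]$ and $W_j\coloneqq\sum_{i<j}w_i$. Suppose that, for every $j=1,\ldots,n$,
\begin{align}
W_j(r_j)&\geq\pi(1-r_j),\label{eq:right}\\
W_j(l_j)&\geq\pi(1-l_j)+\frac{2\pi l_j}{m_j}.\label{eq:left}
\end{align}
Then $\sfd_\X\geq\rho$ on $\Sone\times\Sone$. If in addition $\sum_{i=1}^nw_i(0)\geq\pi$, then the same holds for the capped stack.
\end{lemma}
\begin{proof}
Let $p,q\in\Sone$ and let $\sigma\in[0,2\pi)$ represent $q-p$. Notice that
\begin{equation}\label{eq:tangent}
c\,\sigma+\pi(1-c)=\pi+c(\sigma-\pi)\geq\pi-|\sigma-\pi|=\rho(p,q),\quad\text{ for every }c\in[-1,1].
\end{equation}
Consider a path $\gamma$ from $p$ to $q$ in the stack, of length $\ell(\gamma)$. Let $j$ be the largest index such that some arc of $\gamma$ is assigned to $L_j$, and let $s\coloneqq\int_\gamma\d x$. For each $i<j$ the path crosses $L_i$ in both directions, so $\int|\dot y|\geq2$ on its part in $L_i$. Since the intervals are nested, \eqref{eq:layer} gives
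\[
\ell(\gamma)\geq c\,s+W_j(c),\quad\text{ for every }c\in I_j.
\]
The coordinate $x$ defines a continuous map from $L_1\cup\dots\cup L_j$ to $\R/\frac{2\pi}{m_j}\Z$. Therefore $s-\sigma\in\frac{2\pi}{m_j}\Z$, and there are two cases.
\begin{itemize}
\item[\( (\rm i)\)] If $s\geq\sigma$, we take $c=r_j\geq0$. By \eqref{eq:right}, $\ell(\gamma)\geq r_j\sigma+\pi(1-r_j)$.
\item[\( (\rm ii)\)] If $s\leq\sigma-2\pi/m_j$, we take $c=l_j\leq0$. By \eqref{eq:left},
\[
\ell(\gamma)\geq l_j\sigma-\frac{2\pi l_j}{m_j}+W_j(l_j)\geq l_j\sigma+\pi(1-l_j).
\]
\end{itemize}
In both cases \eqref{eq:tangent} yields $\ell(\gamma)\geq\rho(p,q)$. Finally, a path in the capped stack which meets the cap crosses every layer twice. Taking $c=0$, we see that its length is at least $\sum_iw_i(0)\geq\pi\geq\rho(p,q)$.
\end{proof}

Both our examples begin with the same two layers. Given $a\in(0,1)$ and an integer $m\geq2$, let $m_1=m_2=1$ and
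\begin{equation}\label{eq:first_two}
\begin{aligned}
I_1&\coloneqq[-1,1],&\qquad w_1(c)&\coloneqq\pi\min\Big\{1+c,\ \frac{1-a}{1+a}(1-c)\Big\},\\
I_2&\coloneqq[-a,1],&\qquad w_2(c)&\coloneqq2\pi a\Big(1-\frac1m\Big)\frac{1-c}{1+a}.
\end{aligned}
\end{equation}
The two affine functions defining $w_1$ agree at $c=-a$. We have $w_1(1)=w_2(1)=0$ and
\[
w_1(-a)=\pi(1+a)-2\pi a,\qquad w_1(-a)+w_2(-a)=\pi(1+a)-\frac{2\pi a}m.
\]
Hence \eqref{eq:right} and \eqref{eq:left} hold for $j=1,2$. They also hold for $j=3$, for any third layer with $I_3=[-a,1]$ and $m_3=m$. The areas of the two layers are
\begin{equation}\label{eq:first_areas}
\A(L_1)=2\pi(1-a),\qquad\A(L_2)=2\pi a(1+a)\Big(1-\frac1m\Big).
\end{equation}

\begin{theorem}[Filling by a M\"obius band]\label{thm:mobius}
For every $\eps>0$ there is a Finsler metric on the M\"obius band which is an isometric filling of $(\Sone,\rho)$ and has area at most $\frac74\pi+\eps$.
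\end{theorem}
\begin{proof}
Take $m=2$ and $a=\frac12$ in \eqref{eq:first_two}, and add a third layer with data $([-a,1],0,2)$. By Lemma \ref{lem:shortcut} the stack has no shortcuts. Its subcomplex $L_1\cup L_2$ is a cylinder in which opposite points of the bottom are identified. It is thus a M\"obius band that fills $\rho$, and by \eqref{eq:first_areas} its area is $\pi+\frac34\pi$. We conclude by Lemma \ref{lem:smooth} with $\delta=\rho$ and $\Lambda=1$.
\end{proof}

\section{An orientable filling of the circle}\label{sec:orientable}
In an orientable filling the $m$-fold circle at the bottom of $L_2$ cannot be discarded: it has to be filled. Its multiplicity is what allows us to do so efficiently. We start from an explicit instance of the non-convexity discovered in \cite{BES}. What matters is that a single $m$ works for all hexagons.

\begin{lemma}[Multiples of a hexagonal plane]\label{lem:hexagon}
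There is an integer $m\geq2$ with the following property. Let $F$ be a gauge on $\R^2$ whose dual ball is the image of a regular hexagon under an invertible affine map. Then there exist a parallelogram $D\subseteq\R^2$, an extension $\tilde F$ of $F$ to a gauge on a vector space $V\supseteq\R^2$, and a polyhedral $2$-chain $S$ in $V$ with integer coefficients such that
\[
\partial S=m\,\partial\cur{D},\qquad\A_{\tilde F}(S)\leq\frac67\,m\,\A_F(\cur{D}).
\]
\end{lemma}
\begin{proof}
\step{1}{An identity between $2$-vectors}
Let $V\coloneqq\R^6/\R(1,\ldots,1)$, with basis $e_1,\ldots,e_5$. Each probability vector $\lambda\in\R^6$ defines a gauge on $V$ by
\[
F_\lambda(x)\coloneqq\max_ix_i-\sum_i\lambda_ix_i.
\]
Its dual ball is the standard simplex translated by $-\lambda$. Thus $\Psi\coloneqq\Psi_{F_\lambda}$ does not depend on $\lambda$, and
\[
\Psi(x\wedge x')=\frac1\pi\big|\conv\{(x_i,x_i')\,:\,i=1,\ldots,6\}\big|.
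\]
Let $v\coloneqq(1,1,0,-1,-1,0)$ and $w\coloneqq(0,1,1,0,-1,-1)$. The points $(v_i,w_i)$ are the consecutive vertices of an affinely regular hexagon of area $3$. We claim that
\begin{equation}\label{eq:relation}
v\wedge w=2(e_1+e_2)\wedge(e_3+e_4)+2(e_2+e_3)\wedge(e_4+e_5)+(e_1+e_4)\wedge(e_2+e_5).
\end{equation}
Indeed, in the basis $e_1,\ldots,e_5$ we have $v=(1,1,0,-1,-1)$ and $w=(1,2,2,1,0)$. Writing $e_{ij}\coloneqq e_i\wedge e_j$, both sides are equal to
\[
e_{12}+2e_{13}+2e_{14}+e_{15}+2e_{23}+3e_{24}+2e_{25}+2e_{34}+2e_{35}+e_{45}.
\]
For each of the three wedge products on the right of \eqref{eq:relation}, without its coefficient, the convex hull defining $\Psi$ is the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$. Hence the values of $\Psi$ on the three summands add up to $\frac5{2\pi}=\frac56\Psi(v\wedge w)$.

Let $D_0$ be the parallelogram spanned by $v,w$. Since $\frac56<\frac67$, Theorem \ref{thm:BI} gives a rational polyhedral chain $P$ with $\partial P=\partial\cur{D_0}$ whose area is at most $\frac67$ of that of $D_0$. Fix $m\geq2$ such that $S\coloneqq mP$ has integer coefficients. None of these choices depends on $F$.

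\step{2}{Embedding the given plane}
Let $\xi_1,\ldots,\xi_6$ be the consecutive vertices of $K_F$. Since $0\in K_F$, there is a probability vector $\lambda$ with $\sum_i\lambda_i\xi_i=0$. The linear map $\iota\colon\R^2\to V$ given by $\iota(z)\coloneqq(\xi_i(z))_i$ then satisfies $F_\lambda\circ\iota=F$. The $\xi_i$ are the images of the points $(v_i,w_i)$ under an invertible affine map, and constant vectors vanish in $V$. Hence $\iota$ is an isomorphism onto the span of $v,w$. We identify $\R^2$ with this span, and take $D\coloneqq D_0$ and $\tilde F\coloneqq F_\lambda$.
\end{proof}

\begin{theorem}[Orientable filling of the circle]\label{thm:main}
There is a compact, connected, orientable surface with a Finsler metric which is an isometric filling of $(\Sone,\rho)$ and has Holmes--Thompson area strictly less than $2\pi$.
\end{theorem}
\begin{proof}
Let $m$ be given by Lemma \ref{lem:hexagon}. Set $a\coloneqq\frac1{40m}$ and $h\coloneqq\frac{2\pi a}m$. We parametrise the interval $[-a,1]$ by $t=t(c)\coloneqq\frac{c+a}{1+a}\in[0,1]$.

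\step{1}{The stack}
Let $L_1$, $L_2$ be as in \eqref{eq:first_two}. We add three layers with $m_3=m_4=m_5=m$ and
\[
\begin{aligned}
I_3&\coloneqq\{0\leq t\leq1\},&\qquad w_3&\coloneqq h\min\big\{t,\tfrac14,1-t\big\},\\
I_4&\coloneqq\{0\leq t\leq\tfrac34\},&\qquad w_4&\coloneqq h\big(\tfrac34-t\big),\\
I_5&\coloneqq\{0\leq t\leq\tfrac14\},&\qquad w_5&\coloneqq h\big(\tfrac14-t\big).
\end{aligned}
\]
These intervals are nested, and they contain $c=0$ because $a\leq\frac13$. Let $\X$ be the capped stack of the five layers.

Extend $w_4$ and $w_5$ by zero to $[-a,1]$. Checking the three ranges of $t$, we find $w_3+w_4+w_5=h(1-t)$. On $[-a,1]$ we also have $w_1=\pi(1-a)(1-t)$ and $w_2=(2\pi a-h)(1-t)$. Therefore
\begin{equation}\label{eq:total}
w_1(c)+\dots+w_5(c)=\pi(1+a)(1-t)=\pi(1-c),\quad\text{ for every }c\in[-a,1].
\end{equation}
We already know \eqref{eq:right} and \eqref{eq:left} for $j\leq3$. Let $j\in\{4,5\}$. Then \eqref{eq:left} follows from the case $j=3$, because $l_j=l_3$, $m_j=m_3$ and $W_j\geq W_3$. Moreover, $w_i(r_j)=0$ for every $i\geq j$, so \eqref{eq:right} follows from \eqref{eq:total}. Finally, \eqref{eq:total} gives $\sum_iw_i(0)=\pi$. By Lemma \ref{lem:shortcut}, we have $\sfd_\X\geq\rho$ on $\Sone\times\Sone$.

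\step{2}{The fundamental chain}
Orient the layers and the cap coherently. Let $T$ be the chain with multiplicity $1$ on $L_1$, $L_2$, and multiplicity $m$ on $L_3$, $L_4$, $L_5$ and the cap. The bottom of $L_2$ covers the top of $L_3$ exactly $m$ times, so $\partial T=\cur{\Sone}$. Each layer contributes $2\int_{I_j}w_j$ to the area of $T$. Since $w_2+\dots+w_5=2\pi a(1-t)$, we obtain
\begin{equation}\label{eq:loss}
\A(T)=2\pi(1-a)+2\pi a(1+a)=2\pi+2\pi a^2.
\end{equation}
The contribution of the third layer is
\begin{equation}\label{eq:third}
m\,\A(L_3)=2\int_{I_3}w_3=\frac38(1+a)h\geq\frac{3\pi a}{4m}.
\end{equation}

\step{3}{Surgery in the third layer}
In the coordinates $(t,\zeta)$, the dual ball of the gauge $F$ of $L_3$ has vertices $(0,0)$, $(1,0)$, $(\frac14,\pm\frac h8)$ and $(\frac34,\pm\frac h8)$. It is thus an affinely regular hexagon. Let $D$, $\tilde F$, $S$ be given by Lemma \ref{lem:hexagon}. Changing signs if necessary, we may assume that $D$ is oriented as $L_3$.

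In the interior of $L_3$ choose finitely many disjoint closed parallelograms $D_1,\ldots,D_k$, each a translated and dilated copy of $D$, which cover at least half of the area of $L_3$. Let $S_i$ be the corresponding copy of $S$. We regard the supports of the $S_i$ as disjoint Finsler complexes, with the gauges induced by $\tilde F$, and attach them to $\X$ along the curves $\partial D_i$ only. Call $\X'$ the resulting complex.

By convexity of $\tilde F$, a path in the support of $S_i$ from $z\in\partial D_i$ to $z'\in\partial D_i$ has length at least $\tilde F(z'-z)=F(z'-z)$. This is the length of the segment from $z$ to $z'$ in $D_i$. By Remark \ref{rmk:surgery}, we still have $\sfd_{\X'}\geq\rho$ on $\Sone\times\Sone$.

\step{4}{Conclusion}
The chain $T'\coloneqq T+\sum_i\big(S_i-m\cur{D_i}\big)$ in $\X'$ has integer coefficients and boundary $\cur{\Sone}$. By \eqref{eq:loss} and \eqref{eq:third},
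\[
\A(T')\leq\A(T)-\frac17\cdot\frac12\,m\,\A(L_3)\leq2\pi+2\pi a^2-\frac{3\pi a}{56m}=2\pi-\frac{\pi a}m\Big(\frac3{56}-\frac1{20}\Big)<2\pi.
\]
Lemma \ref{lem:chain} turns $T'$ into an orientable filling of $\rho$ of area less than $2\pi$. Lemma \ref{lem:smooth}, with $\delta=\rho$, $\Lambda=1$ and $\eps$ small, then provides the required Finsler metric.
\end{proof}

\begin{remark}{\rm We point out two limitations of the argument.
\begin{itemize}
\item[\( (\rm i)\)] In $L_2$ and $L_3$, horizontal motion costs $1$ in one direction and $a$ in the other. This asymmetry is what makes \eqref{eq:third} linear in $a$. If the intervals $I_j$, $j\geq3$, were contained in $[-a,a]$, then the wrapped part would only have area of order $a^2/m$.
\item[\( (\rm ii)\)] The genus of the surface and the amount of area saved depend on the chain furnished by Theorem \ref{thm:BI}. We do not estimate them.\fr
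\end{itemize}
}\end{remark}

\section{No Finsler surface is a minimal filling}\label{sec:all}
We now transfer Theorem \ref{thm:main} to the Euclidean plane, then to every Minkowski plane, and finally to every Finsler surface.

\begin{lemma}[Euclidean discs]\label{lem:euclid}
The chordal distance $2\sin(\rho/2)$ on the boundary of the Euclidean unit disc has an orientable filling of area less than $\pi$.
\end{lemma}
\begin{proof}
Let $N$ be the surface given by Theorem \ref{thm:main}, and let $A<2\pi$ be its area. Fix $b\in(0,1)$ and set $\theta\coloneqq\arccos b$. On $\Sone\times[0,\theta]$ consider the field of gauges whose dual ball at $(x,y)$ is the convex hull of the points
\[
(\pm\cos y,0),\qquad\big(\pm b,\pm(\cos y-b)\big).
\]
Multiply the metric of $N$ by $b$ and glue $N$ to $\Sone\times\{\theta\}$. We obtain an orientable surface $M$ with boundary $\Sone\times\{0\}$.

Consider a path between $p,q\in\partial M$. Let $y_0$ be the largest value of $y$ along it, so that $y_0=\theta$ if it meets $N$, and let $c\coloneqq\cos y_0\in[b,1]$. For $y\leq y_0$ the points $(\pm c,\pm(\cos y-c))$ lie in the dual ball, so the gauge is at least $c|\dot x|+(\cos y-c)|\dot y|$. If the path makes an excursion into $N$, then $c=b$, and the length of the excursion is at least $c$ times the arc distance between its endpoints. Hence the length of the whole path is at least
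\[
c\,\rho(p,q)+2\int_0^{y_0}(\cos y-c)\,\d y=2\sin y_0+\big(\rho(p,q)-2y_0\big)\cos y_0\geq2\sin\frac{\rho(p,q)}2,
\]
where we used the concavity of the sine on $[0,\frac\pi2]$. Thus $M$ is a filling of the chordal distance.

The dual ball at $(x,y)$ has measure $2(\cos^2y-b^2)$, so the area of the cylinder is
\[
4\int_0^\theta(\cos^2y-b^2)\,\d y=\pi-2\pi b^2+4\int_\theta^{\pi/2}(b^2-\cos^2y)\,\d y\leq\pi-2\pi b^2+2\pi b^3.
\]
In the last step we used $\frac\pi2-\theta=\arcsin b\leq\frac\pi2b$. Therefore $\A(M)\leq\pi-(2\pi-A)b^2+2\pi b^3$, which is less than $\pi$ for small $b$.
\end{proof}

\begin{proposition}[Minkowski planes]\label{prop:minkowski}
Let $F$ be a Minkowski norm on $\R^2$. Then there is a solid ellipse $B$, centred at the origin, such that the boundary datum $(p,q)\mapsto F(q-p)$ on $\partial B$ has an orientable filling of area less than $\A_F(\cur{B})$.
\end{proposition}
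\begin{proof}
\step{1}{Splitting off an ellipse}
The odd function $v\mapsto F(v)-F(-v)$ vanishes at some $v\neq0$. We may therefore choose linear coordinates in which $F(e_1)=F(-e_1)=1$. Let $B$ be the unit disc in these coordinates. The dual ball has the form
\[
K=\big\{(c,\zeta)\,:\,|c|\leq1,\ -g_-(c)\leq\zeta\leq g_+(c)\big\},
\]
where $g_\pm$ are concave and $g_\pm(0)>0$. The curve $\partial K$ is smooth, has positive curvature, and has vertical tangents at $c=\pm1$. Hence $1+(g_\pm')^2$ is comparable to $(1-c^2)^{-1}$. The formula for the curvature of a graph then gives $-g_\pm''\geq\kappa(1-c^2)^{-3/2}$ on $(-1,1)$, for some $\kappa>0$.

Consequently, if $g(c)\coloneqq\lambda\sqrt{1-c^2}$ with $\lambda>0$ small, then the functions $g_\pm-g$ are concave and positive at $0$. Their sum is non-negative, since it is concave and vanishes at $\pm1$. It follows that
\[
\begin{aligned}
K_1&\coloneqq\big\{(c,\zeta)\,:\,|c|\leq1,\ |\zeta|\leq2g(c)\big\},\\
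K_2&\coloneqq\big\{(c,\zeta)\,:\,|c|\leq1,\ -2(g_--g)(c)\leq\zeta\leq2(g_+-g)(c)\big\}
\end{aligned}
\]
are compact convex sets containing the origin, and $K_1$ is a centred ellipse. Moreover, $|K_1|+|K_2|=2|K|$, and each $(c,\zeta)\in K$ is the midpoint of two points $(c,\zeta_1)\in K_1$ and $(c,\zeta_2)\in K_2$.

\step{2}{Lamination}
Divide the plane into horizontal strips of height $1/n$. On the disc $(1-\frac1n)B$ we use the gauges with dual balls $K_1$ and $K_2$ on alternate strips. On the remaining annulus we use $C$ times the Euclidean norm, where $C$ is a large constant independent of $n$. Call $B_n$ the resulting Finsler complex.

Given $\xi=(c,\zeta)\in K$, choose $\zeta_1,\zeta_2$ as above. Let $u(x,y)\coloneqq cx+\varphi(y)$, where $\varphi(0)=0$ and $\varphi'=\zeta_i$ on the strips carrying $K_i$. Then $|\nabla u|$ and $n|u-\xi|$ are bounded, uniformly in $n$ and $\xi$. Interpolating radially between $u$ and $\xi$ on the annulus, we obtain a function that equals $\xi$ on $\partial B$. If $C$ is large enough, its increment along any path in $B_n$ is at most the length of that path. Hence $\sfd_{B_n}(p,q)\geq\xi(q-p)$ for every $p,q\in\partial B$. Taking the supremum over $\xi\in K$, we see that $B_n$ is a filling of the given datum.

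\step{3}{Surgery in the Euclidean strips}
As $n\to\infty$, the area of $B_n$ tends to $\frac12(|K_1|+|K_2|)=|K|=\A_F(\cur{B})$, and the area of the region carrying $K_1$ tends to $\frac12|K_1|$. The gauge of that region is a Euclidean norm. In its interior choose finitely many disjoint closed discs, round for that norm, which cover at least half of its area.

By Lemma \ref{lem:euclid} and scaling, each of these discs can be replaced by an orientable filling of its boundary distance whose area is smaller by a fixed factor $1-\beta$, where $\beta>0$ is universal. By Remark \ref{rmk:surgery}, the result is an orientable filling of the given datum. Its area is at most $\A_F(\cur{B})-\frac\beta4|K_1|+o(1)$ as $n\to\infty$, which proves the statement.
\end{proof}

\begin{theorem}[Handles always save area]\label{thm:all}
Let $M_0$ be a compact connected surface with $\partial M_0=\Sone$, endowed with a Finsler metric. Then there is a surface $M$, obtained from $M_0$ by connected sum with a closed orientable surface, and a Finsler metric on $M$ such that
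\[
\sfd_M\geq\sfd_{M_0}\ \text{ on }\Sone\times\Sone,\qquad\A(M)<\A(M_0).
\]
\end{theorem}
\begin{proof}
Take a chart centred at an interior point of $M_0$, and let $F$ be the Minkowski norm at that point. Let $B$ and the filling $N$ be given by Proposition \ref{prop:minkowski}. Choose $\eps>0$ such that $(1+\eps)^4\A(N)<\A_F(\cur{B})$. If $r$ is small, then on $rB$ the metric of $M_0$ lies between $(1+\eps)^{-1}F$ and $(1+\eps)F$.

Replace $rB$ by $N$, with its gauges multiplied by $(1+\eps)r$. A path in the new piece from $z$ to $z'$, where $z,z'\in\partial(rB)$, has length at least $(1+\eps)F(z'-z)$. This is at least the original length of the segment from $z$ to $z'$. By Remark \ref{rmk:surgery}, the new surface is a filling of $\sfd_{M_0}|_{\Sone\times\Sone}$. The new piece has area $(1+\eps)^2r^2\A(N)$, while the old one has area at least $(1+\eps)^{-2}r^2\A_F(\cur{B})$. Thus the total area has decreased, and Lemma \ref{lem:smooth} concludes the proof.
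\end{proof}

\section{Applications to integral currents}\label{sec:applications}
We return to the comparison between currents and parametrised objects. Let $V$ be a finite-dimensional vector space with an auxiliary Euclidean structure, and let $\mathscr I_2(V)$ be the group of integral $2$-currents in $V$. Write ${\sf N}(T)={\sf M}(T)+{\sf M}(\partial T)$. An integral current $T$ is \textbf{indecomposable} if it is not the sum of two non-zero integral currents $R$, $R'$ with ${\sf N}(T)={\sf N}(R)+{\sf N}(R')$.

We use two facts from \cite{BDP}. First, every integral current $T$ is an at most countable sum of indecomposable ones $T_i$, with $\|T\|=\sum_i\|T_i\|$ and $\|\partial T\|=\sum_i\|\partial T_i\|$. Second, the current associated with an injective Lipschitz loop is indecomposable.

From now on $B$ is the Euclidean unit disc. A \textbf{flat disc} in $V$ is the image $D=\iota(B)$ of an injective affine map $\iota\colon\R^2\to V$.

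\begin{theorem}[Discs versus integral currents]\label{thm:currents}
There exist a finite-dimensional vector space $V$ and a Minkowski norm $F$ on $V$ with the following properties.
\begin{itemize}
\item[\( (\rm i)\)] For every flat disc $D=\iota(B)$ and every Lipschitz map $\varphi\colon B\to V$ with $\varphi=\iota$ on $\partial B$,
\[
\int_B\Psi_F(\partial_1\varphi\wedge\partial_2\varphi)\,\d z\geq\A_F(\cur{D}).
\]
\item[\( (\rm ii)\)] There exist a flat disc $D$ and an indecomposable current $S\in\mathscr I_2(V)$ such that
\[
\partial S=\partial\cur{D},\qquad\A_F(S)<\A_F(\cur{D}).
\]
\item[\( (\rm iii)\)] For the same $D$, there is a sequence $(S_j)_j\subseteq\mathscr I_2(V)$ with $\partial S_j=\partial\cur{D}$ and bounded mass, which converges to $\cur{D}$ in the flat norm and satisfies $\sup_j\A_F(S_j)<\A_F(\cur{D})$.
\end{itemize}
\end{theorem}
\begin{proof}
\step{1}{Minimality among discs}
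We show that \( (\rm i)\) holds for every Minkowski norm. Let $\delta(p,q)\coloneqq F(\iota(q)-\iota(p))$ for $p,q\in\partial B$. Given $p_i\in\partial B$, the Lipschitz function $u_i\coloneqq F(\varphi-\iota(p_i))$ extends $\delta(p_i,\cdot)$. It satisfies $\d u_i\leq F\circ\d\varphi$ almost everywhere, and the dual ball of $F\circ\d\varphi$ has measure $\pi\Psi_F(\partial_1\varphi\wedge\partial_2\varphi)$. Hence Lemma \ref{lem:smooth} applies, with $A$ equal to the integral in \( (\rm i)\). We compare the resulting Finsler discs with the constant metric $F\circ\d\iota$ by means of Theorem \ref{thm:ivanov}, and let $\eps\to0$.

\step{2}{A current of smaller area}
Let $M$ be the filling given by Lemma \ref{lem:euclid}. Since $\A(M)<\pi$, there is a regular polygon $P$ inscribed in the unit circle with $|P|>\A(M)$. Let $\xi_1,\ldots,\xi_n$ be its vertices, and define
\[
V\coloneqq\Big\{x\in\R^n\,:\,\sum_ix_i=0\Big\},\qquad F(x)\coloneqq\max_ix_i,\qquad\iota(z)\coloneqq(\xi_i\cdot z)_i.
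\]
The gauge $F$ is positive on $V\setminus\{0\}$, and the flat disc $D\coloneqq\iota(B)$ has area $\A_F(\cur{D})=|P|$.

The functions $u_i(z)\coloneqq\inf_{p\in\partial B}\big(\xi_i\cdot p+\sfd_M(p,z)\big)$ are Lipschitz on $M$, and their differentials lie in the dual balls almost everywhere. Since $M$ fills the chordal distance, $u_i(p)=\xi_i\cdot p$ on $\partial B$. Hence
\[
\varphi\coloneqq\Big(u_i-\frac1n\sum_ku_k\Big)_{i=1}^n\colon M\to V
\]
agrees with $\iota$ on the boundary. As $M$ is orientable, $S\coloneqq\varphi_\#\cur{M}$ is an integral current with $\partial S=\partial\cur{D}$. Translating a convex hull does not change its measure, so the area formula gives
\[
\A_F(S)\leq\frac1\pi\int_M\big|\conv\{\d u_1,\ldots,\d u_n\}\big|\,\d z\leq\A(M)<\A_F(\cur{D}).
\]
The strict inequality persists when $F$ is replaced by a Minkowski norm lying between $F$ and $(1+\eps)F$, with $\eps$ small. We make this replacement.

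\step{3}{Indecomposability}
Decompose $S=\sum_iT_i$ into indecomposable currents, and choose $i$ with $\partial T_i\neq0$. Then ${\sf M}(\partial S)={\sf M}(\partial T_i)+{\sf M}(\partial S-\partial T_i)$. Since $\partial S$ is associated with an injective loop, it is indecomposable, whence $\partial T_i=\partial S$. The inequality $\|T_i\|\leq\|S\|$ implies that $\A_F(T_i)\leq\A_F(S)$. Replacing $S$ by $T_i$ proves \( (\rm ii)\).

\step{4}{Failure of lower semicontinuity}
Write $\A_F(S)=(1-\beta)\A_F(\cur{D})$, where $\beta>0$. The cycle $S-\cur{D}$ has compact support, so it bounds an integral $3$-current $R$. In $D$ choose finitely many disjoint homothetic copies of $D$, with ratios $0<r_k\leq1/j$ such that $\frac12\leq\sum_kr_k^2\leq1$. Let $S_j$ be obtained from $\cur{D}$ by replacing each of them with the corresponding copy of $S$. Then $\partial S_j=\partial\cur{D}$, and
\[
{\sf M}(S_j)\leq{\sf M}(\cur{D})+{\sf M}(S),\qquad\A_F(S_j)\leq\Big(1-\frac\beta2\Big)\A_F(\cur{D}).
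\]
The flat norm of $S_j-\cur{D}$ is at most ${\sf M}(R)\sum_kr_k^3\leq{\sf M}(R)/j$. This proves \( (\rm iii)\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK}
L.~Ambrosio and B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem{BCIK}
V.~Bangert, C.~Croke, S.~Ivanov, and M.~Katz, \emph{Filling area conjecture and ovalless real hyperelliptic surfaces}, Geom. Funct. Anal. \textbf{15} (2005), 577--597.

\bibitem{BDP}
P.~Bonicatto, G.~Del~Nin, and E.~Pasqualetto, \emph{Decomposition of integral metric currents}, J. Funct. Anal. \textbf{282} (2022), 109378.

\bibitem{BI02}
D.~Burago and S.~Ivanov, \emph{On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume}, Ann. of Math. (2) \textbf{156} (2002), 891--914.

\bibitem{BI04}
D.~Burago and S.~Ivanov, \emph{Gaussian images of surfaces and ellipticity of surface area functionals}, Geom. Funct. Anal. \textbf{14} (2004), 469--490.

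\bibitem{BI12}
D.~Burago and S.~Ivanov, \emph{Minimality of planes in normed spaces}, Geom. Funct. Anal. \textbf{22} (2012), 627--638.

\bibitem{BES}
H.~Busemann, G.~Ewald, and G.~C. Shephard, \emph{Convex bodies and convexity on Grassmann cones. I--IV}, Math. Ann. \textbf{151} (1963), 1--41.

\bibitem{cossarini}
M.~Cossarini, \emph{Discrete surfaces with length and area and minimal fillings of the circle}, Ph.D. thesis, IMPA, 2018.

\bibitem{DLY}
A.~De~Rosa, Y.~Lei, and R.~Young, \emph{Construction of fillings with prescribed Gaussian image and applications}, arXiv:2401.10858.

\bibitem{federer}
H.~Federer, \emph{Geometric measure theory}, Springer, New York, 1969.

\bibitem{gromov}
M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem{ivanov1}
S.~Ivanov, \emph{On two-dimensional minimal fillings}, St. Petersburg Math. J. \textbf{13} (2002), 17--25.

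\bibitem{ivanov2}
S.~Ivanov, \emph{Filling minimality of Finslerian 2-discs}, Proc. Steklov Inst. Math. \textbf{273} (2011), 176--190.

\bibitem{pu}
P.~M. Pu, \emph{Some inequalities in certain nonorientable Riemannian manifolds}, Pacific J. Math. \textbf{2} (1952), 55--71.

\bibitem{zust1}
R.~Z\"ust, \emph{The Riemannian hemisphere is almost calibrated in the injective hull of its boundary}, arXiv:2104.04498.

\bibitem{zust2}
R.~Z\"ust, \emph{Examples of absolutely minimal polyhedral chains in maximum norm spaces}, arXiv:2610.29593.

\end{thebibliography}
\end{document}
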